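\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{example}[equation]{Example}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\qed}{\hfill $\Box$\par\medskip}
\newcommand{\proof}{\noindent{\bf Proof\ \ }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ot}{\otimes}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ep}{\epsilon}
\newcommand{\db}{\bar d}

\title{Ends and Splittings\\ of Finitely Generated Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent
{\bf Abstract.} We prove an analogue of Stallings' theorem on ends for arbitrary finitely generated Lie algebras over an algebraically closed field of characteristic $0$. Such an algebra $L$ has $H^1(L,U(L))\neq0$ if and only if it is a nontrivial free product, or is obtained from a subalgebra $K$ by freely adjoining a nonzero left ideal of $U(K)$. The main tool is the action of $L$ on a bosonic Fock space attached to a $1$-cocycle.
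\end{small}

\vskip.25truein
\section{Introduction}

In 1968, J.R. Stallings \cite{St} showed that a finitely generated torsion-free group $G$ with more than one end, that is, with $H^1(G,\Z G)\neq0$, is infinite cyclic or a nontrivial free product. It follows that finitely generated groups of cohomological dimension one are free.

G.L. Feldman \cite{F} carried the notion of ends over to Lie algebras, where the corresponding condition is $H^1(L,U(L))\neq0$. Starting from an example of Shirshov \cite{Sh}, he found that the literal translation of Stallings' theorem is false. Kochloukova and Mart\'{\i}nez-P\'erez \cite[Corollary 6.5]{KM} later gave a graded counterexample. To our knowledge, the literature contains no description of the finitely generated Lie algebras with more than one end. Such a description must cover those of cohomological dimension one, whose freeness is the subject of a question of Bourbaki, and fails in characteristic $p>2$ \cite{MUZ}.

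We solve this problem in characteristic $0$. Just one construction has to be added to free products. Let $K$ be a Lie algebra, and let $E$ be a $K$-module containing the adjoint module $K$. Write $K\langle E\rangle$ for the Lie algebra generated by the vector space $E$ with the relations $[x,y]=x.y$ for $x\in K$, $y\in E$. We call $K\langle E\rangle$ a {\it free adjunction} if $E/K$ is isomorphic to a nonzero left ideal of $U(K)$. The unit ideal gives the free product of $K$ with a line. Our main result, Theorem \ref{main}, says that {\em a finitely generated Lie algebra over an algebraically closed field of characteristic $0$ has more than one end if and only if it is a free product of two nonzero subalgebras or a free adjunction.} We assume no grading, finite presentation, residual property, or bound on cohomological dimension. Over any field of characteristic $0$, the same criterion applies after extending scalars, since this does not affect the vanishing of $H^1(L,U(L))$.

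A cocycle $d:L\to U(L)$ makes $L$ act on the Fock space $S(U(L))$, each element acting as the sum of a creation operator and a quadratic operator. The quadratic part is the bosonic realization of a module, in the form given by Lau \cite[\S2 and Example 6.1]{L}. Twisting such an action by a cocycle goes back to Araki \cite{A}. We use this module to produce new cocycles from old ones.

As in the case of groups, the splitting comes from a minimal object. We choose a noninner cocycle and a filtration of $L$ which the cocycle raises as little as possible. If the amount is positive, we show that the leading term of the cocycle is nilpotent, up to an inner cocycle (\S5). A nilpotent leading term allows the filtration to be improved by a fixed step (\S4). So some noninner cocycle preserves a filtration, and this gives the splitting (\S6).

\section{Cocycles and Weight Functions}

The field $\kk$ is algebraically closed of characteristic $0$. For a Lie algebra $L$, let $U=U(L)$, with coproduct $\Delta$, counit $\ep$, antipode $\sigma$, and augmentation ideal $I$. For any module $W$, the module $U\ot W$ is free on $1\ot W$.

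A {\it cocycle} is a linear map $d:L\to U$ with $d[x,y]=x\,dy-y\,dx$. Cocycles form a right $U$-module. The {\it inner} ones are $\delta_u(x)=xu$, and we put $\delta=\delta_1$. A subalgebra $B$ is {\it invariant} if $d(B)\subseteq U(B)$. An {\it invariant ideal} is an ideal $N$ with $d(N)\subseteq NU$. Extend $d$ to $U$ by $d(1)=0$ and $d(ux)=u\,dx$, and let $T_d=(1\ot d)\Delta$. Then
\begin{equation}\label{T}
T_d(x)=1\ot dx,\qquad T_d(uv)=\Delta(u)T_d(v)+T_d(u)(v\ot1).
\end{equation}

\begin{lemma}\label{kerT}
Let $K$ be the common kernel in $L$ of a family of cocycles $d$.
\begin{itemize}
\item[{\rm (i)}] The common kernel of the maps $T_d$ is $U(K)$.
\item[{\rm (ii)}] A left ideal $J$ with $T_d(J)\subseteq J\ot U$ for all $d$ is generated by $J\cap U(K)$.
\end{itemize}
\end{lemma}

\proof Filter $U$ by the spaces $(\kk+L)^jU(K)$, so that $\gr U=S(L/K)\ot U(K)$. For $\lambda\in U^*$, the operator $(1\ot\lambda)T_d$ lowers the filtration by one. By (\ref{T}), its symbol is differentiation along $\lambda\circ d\in(L/K)^*$. These functionals separate the points of $L/K$, which gives (i). In (ii), $\gr J$ is an $S(L/K)$-submodule closed under differentiation, so it is generated in degree $0$.\qed

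Let $M_d=\kk\xi\oplus U$ be the extension of $\kk$ by $U$ in which $x.\xi=dx$. The kernel of $M_d^{\ot m}\to\kk$ is free on the tensors $b=\xi^{\ot i}\ot1\ot b'$, where $b'$ runs over a basis of $M_d^{\ot(m-i-1)}$. Indeed, the position of the first factor in $U$ filters this kernel with free quotients. An element is expanded in this basis by repeated use of
\begin{equation}\label{rewrite}
\xi^{\ot i}\ot xu\ot b'=x.(\xi^{\ot i}\ot u\ot b')-\xi^{\ot i}\ot u\ot x.b'-(x.\xi^{\ot i})\ot u\ot b'.
\end{equation}
For $u\in U$, define $\varphi_b(u)\in U$ by
$$\sum_i\xi^{\ot i}\ot u\ot\xi^{\ot(m-i-1)}=\sum_b\varphi_b(u).b.$$
The maps $d_b=\varphi_b\circ d$ are the coordinates of $x\mapsto x.\xi^{\ot m}$, so they are cocycles.

We say that $d'$ is {\it derived} from $d$ if, for some $m$, there is a module map $M_d^{\ot m}\to M_{d'}$ commuting with the projections to $\kk$. Equivalently, $d'=\delta_u+\sum_bd_bu_b$ for some $u,u_b\in U$. This relation is transitive, and is unaffected by adding an inner cocycle to $d$. For two cocycles $d',d''$, put
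\begin{equation}\label{Phi}
\Phi_{d',d''}(x)=T_{d''}(d'x)+T_{d'}(d''x)^{\op}=\sum_p\Delta(\Phi_p(x))(1\ot p),
\end{equation}
where $\op$ interchanges the factors and $p$ runs over a basis of $U$. (Such coordinates are familiar from pseudoalgebras \cite{BDK}.) By (\ref{T}), the assignments
\begin{equation}\label{retract}
u\ot\xi\mapsto T_{d''}(u),\qquad \xi\ot u\mapsto T_{d'}(u)^{\op},\qquad u\ot v\mapsto-u\ot v
\end{equation}
define a module map from $\ker(M_{d'}\ot M_{d''}\to\kk)$ to $U\ot U$. It sends $x.(\xi\ot\xi)$ to $\Phi_{d',d''}(x)$. Thus {\em if $d'$ and $d''$ are derived from $d$, so is every $\Phi_p$.}

\medskip
Our {\it graded} Lie algebras have finite-dimensional components, with degrees that are at least $1$ and lie in a discrete subgroup of $\mathbb Q$. Such an algebra is free if and only if $H_2(L,\kk)=0$. Its cohomological dimension is the supremum of the $q$ with $H_q(L,\kk)\ne0$.

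A {\it weight function} $w$ on $L$ takes values in a discrete subgroup of $\mathbb Q$, except that $w(0)=-\infty$, and satisfies
$$w(\alpha x+y)\leq\max(w(x),w(y)),\qquad w([x,y])\leq w(x)+w(y).$$
We use two kinds. Either $L$ is graded and the sublevel sets are graded ($w$ is {\it homogeneous}), or $w\geq1$ on $L\setminus0$ and the sublevel sets are finite-dimensional ($w$ is {\it proper}). Nonnegative weights on a set of generators {\it generate} a weight function, the largest one not exceeding them.

Extend $w$ to $U$ using PBW monomials in a basis adapted to $w$, so that $\gr U=U(\gr L)$. A cocycle has {\it weight at most $\kappa$} if $w(dx)\leq w(x)+\kappa$ for all $x$. This can be checked on weighted generators. The cocycle then has a {\it leading term} $\db$, a cocycle of $\gr L$ of weight $\kappa$.

Form the tensors $b$ from PBW monomials. Let $w(b)$ be the total weight of the factors of $b$ lying in $U$, minus $\kappa$ for each such factor. By (\ref{rewrite}), $d_b$ has weight at most $-w(b)$, and its leading term is $\db_b$. Likewise, if $L$ is graded and $d$ is homogeneous, then $\deg d_b=-\deg b$.

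\begin{lemma}\label{least}
Suppose that $d$ has weight at most $\kappa$ for some weight function $w_1\geq w_0$. Then there is a least such function $w$, and
$$w(x)=\max(w_0(x),\,w(dx)-\kappa).$$
Its construction commutes with restriction to invariant subalgebras.
\end{lemma}

\proof Put $w^{(0)}=w_0$ and $w^{(j+1)}(x)=\max(w_0(x),w^{(j)}(dx)-\kappa)$. This sequence is increasing, and the cocycle identity shows that its terms are weight functions. It is bounded by $w_1$, so it stabilizes on each finite-dimensional subspace. The limit has the stated properties.\qed

For the rest of the paper, fix positive integers $n$ and $e_0$.

\begin{definition}
Let $L$ be graded, and let $d$ be a homogeneous cocycle of degree $e$, where $0<e\leq e_0$. The pair $(L,d)$ is {\bf admissible} if:
\begin{itemize}
\item[{\rm (A1)}] Every homogeneous derived cocycle of degree at most $\max(0,e-1)$ is inner.
\item[{\rm (A2)}] For every $D$, and all homogeneous $x_0,\ldots,x_n\in L$ and homogeneous derived cocycles $d_0,\ldots,d_n$, the matrix $(d_j(x_i))$ is singular over the skew field of fractions of $U(L/L_{>D})$.
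\end{itemize}
A nonzero homogeneous $x\in L$ is {\bf elliptic} if $dx=xv$ for some $v\in U_e$.
\end{definition}

Note that $L$ need not be finitely generated. By (A1), derived cocycles of negative degree vanish.

\begin{lemma}\label{inherit}
Admissibility passes to $d+\delta_v$ for $v\in U_e$, to graded invariant subalgebras, to quotients by graded invariant ideals, and to $(\gr L,\db)$ for a homogeneous weight function.
\end{lemma}

\proof The first assertion is clear. It suffices to check (A1) and (A2) on $\delta$ and the $d_b$: once the $d_b$ of negative degree vanish, each homogeneous derived cocycle is a finite combination of these. In each of the other three cases, the new coordinates are induced by old ones, so (A1) persists.

A singular matrix over the Ore domain $U(L/L_{>D})$ kills a nonzero column with entries in that ring. For $\gr L$, take the leading term of the column. For a quotient, factor out one central element at a time, first dividing the column by the largest possible power of that element. For a subalgebra, use the inclusion of skew fields.\qed

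\section{Fock Space}

Let $P$ be a module over a Lie algebra $B$, and let $d:B\to P$ be a cocycle. The {\it Fock space} $\F(P)$ is the symmetric algebra $S(P)$, with $x\in B$ acting by
$$dx+\sum_\alpha(x.p_\alpha)\frac{\partial}{\partial p_\alpha},$$
where $\{p_\alpha\}$ is a basis of $P$. The spaces $S^{>m}(P)$ are submodules. We write $\F_m(P)=\F(P)/S^{>m}(P)$, and a superscript $+$ denotes the kernel of the projection to $\kk$. We omit $P$ when $P=U$.

\begin{lemma}\label{free}
If $d$ is injective and $P=d(B)\oplus P'$, then the action gives an isomorphism of filtered modules $U(B)\ot S(P')\to\F(P)$. In particular, $\F(P)$ is free.
\end{lemma}

\proof The associated graded map is multiplication $S(d(B))\ot S(P')\to S(P)$.\qed

\begin{lemma}\label{detect}
Let $d:L\to U$ be a cocycle.
\begin{itemize}
\item[{\rm (i)}] The module $\F_m^+$ is projective, and $S^m(U)$ is a direct summand of it.
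\item[{\rm (ii)}] Every module map $\varphi:\F_m^+\to U$ has the form $\sum_b\varphi_bu_b$ on $S^1(U)$. Hence $\varphi\circ d$ is derived from $d$.
\item[{\rm (iii)}] Let $N$ be an ideal. If the class of $a\in N$ in $H_1(N,\kk)$ does not lift to $H_1(N,\F_m)$, then $\varphi(da)\notin NU$ for some such $\varphi$.
\end{itemize}
In the presence of gradings, the splitting in {\rm (i)} and the map in {\rm (iii)} can be chosen homogeneous.
\end{lemma}

\proof The module $\F_m^+$ is filtered by the $S^j(U)$, which are summands of the free modules $U^{\ot j}$. This proves (i). The map $\xi^{m-j}p_1\cdots p_j\mapsto(m-j)!\,p_1\cdots p_j$ identifies $\F_m$ with the summand $S^m(M_d)$ of $M_d^{\ot m}$, which proves (ii). The hypothesis of (iii) says that $da\notin N.\F_m^+$. Now use a dual basis for the projective module $\F_m^+$.\qed

We always grade $\F$ by shifting the grading of $U$ so that $d$ has degree $0$. The next result shows how the annihilation operators act on top homology.

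\begin{proposition}\label{lift}
Let $\nu$ be a discrete nonnegative grading of $L$ for which $d$ has degree $\kappa$. Let $B$ be a $\nu$-graded subalgebra, concentrated in positive degrees, of cohomological dimension at most $q$, where $q\geq1$. Suppose that $H_q(B,\kk)$ vanishes in degrees greater than $h$. Let $A$ be the space of classes of degree $h$ that lift to $H_q(B,\F_m)$ for all $m$. Then there is a natural map
$$\rho:A\to A\ot U_{\nu=\kappa}$$
whose components $(1\ot\lambda)\rho$ commute. If $\rho(a)=a\ot v$ with $a\neq0$, then $d+\delta_v$ is not injective on $B$.
\end{proposition}

\proof The functor $H=H_q(B,-)$ is left exact and kills projectives. Hence $H(\F_m\ot W)\to H(W)$ is injective for every $W$. In particular, each $a\in A$ has a unique lift $a_m\in H(\F_m)$.

Let $J=U_{\nu>\kappa}$ and $V=U/J$. After the shift, $V$ lies in degrees at most $0$, and $V_0=U_{\nu=\kappa}$ is a trivial $B$-submodule. Since $d(B)\subseteq J$, the map
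$$\nabla:\F_m\to\F_{m-1}\ot V,\qquad f\mapsto\sum_\alpha\frac{\partial f}{\partial p_\alpha}\ot(p_\alpha+J)$$
is $B$-linear. Its kernel is $\F_m(J)$.

The module $V/V_0$ has a finite filtration by trivial modules of negative degree, so $H(V/V_0)$ vanishes in degree $h$. The same then holds for $H(\F_{m-1}\ot V/V_0)$. Therefore $\nabla a_m\in H(\F_{m-1})\ot V_0$. Its image in $H(\kk)\ot V_0$ is independent of $m$, and we call it $\rho(a)$. It lies in $A\ot V_0$. Second derivatives are symmetric, and $H(\kk)\ot V_0\ot V_0$ embeds in $H(V\ot V)$, so the components of $\rho$ commute.

Suppose that $\rho(a)=a\ot v$. Multiplication by $\exp(-v)$ identifies $\F_m$ with the corresponding module for $d+\delta_v$, and $\nabla(\exp(-v)a_m)=0$. By left exactness, $a$ lifts to $H(\F_m(J))$, now formed with $d+\delta_v$. As $J$ lies in positive degrees, this group agrees with $H(\F(J))$ in degree $h$ for large $m$. If $d+\delta_v$ were injective on $B$, Lemma \ref{free} would give $a=0$.\qed

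\begin{proposition}\label{separate}
Let $L$ be graded, with $H_q(L,\kk)$ finite-dimensional for every $q$, and let $d$ have degree $e>0$. Suppose that $dx=0$ and $dy=yv$ for nonzero $x,y\in L$ and nonzero $v\in U_e$. Then some derived cocycle of degree $0$ is not inner.
\end{proposition}

\proof Let $\mathcal O$ be the symmetric algebra of the graded dual of $U$, with $U_i^*$ in degree $e-i$. It consists of polynomial functions on $U$, and $z\in L$ acts on it as the vector field $p\mapsto-(zp+dz)$. Let $\mathfrak i$ be the ideal generated by the finite-dimensional submodule $Y=\bigoplus_{i<e}U_i^*$. Both $0$ and $-v$ are zeros of $\mathfrak i$. We will find an invariant function of degree $0$ separating them.

The trivial module has a resolution by finitely generated graded free modules. Also, $\mathcal O/\kk$ is filtered by summands of graded duals of free modules. So for $j\geq1$ and finite-dimensional graded $W$, the space $H^j(L,\mathcal O\ot W)$ is a quotient of $H^j(L,W)$. The minimal $GL(Y)$-equivariant resolution of $S^{\geq k}(Y)$ gives a resolution of $\mathfrak i^k$ of length at most $\dim Y$. Its terms are modules $\mathcal O\ot W$, with $W$ finite-dimensional, and the least degree in $W$ tends to infinity with $k$. Consequently:
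\begin{itemize}
\item[(a)] $H^1(L,\mathfrak i^k/\mathfrak i^{k+1})$ is finite-dimensional for every $k$;
\item[(b)] $H^1(L,\mathfrak i^k)$ vanishes in degree $0$ for large $k$.
\end{itemize}

Any $\lambda\in U_e^*$ with $\lambda(v)\neq0$ is an invariant of $\mathcal O/\mathfrak i$ of degree $0$ separating $0$ and $-v$. Suppose that $f$ is such an invariant of $\mathcal O/\mathfrak i^k$. Let $o\in H^1(L,\mathfrak i^k/\mathfrak i^{k+1})$ be the obstruction to lifting it. For a polynomial $g$, the obstruction for $g(f)$ is $g'(f)o$. By (a), $\chi(f)o=0$ for some nonzero polynomial $\chi$. Hermite interpolation gives $g$ with $\chi\mid g'$ and $g(f(0))\neq g(f(-v))$. Thus a separating invariant exists modulo every $\mathfrak i^k$. By (b), one exists in $\mathcal O$.

Normalize this invariant $f$ by $f(0)=0$ and $f(-v)=1$. Differentiating $f$ at $0$ defines a module map $\F_m^+\to\kk$ for large $m$. Lift it to a map $\varphi:\F_m^+\to U$ of degree $0$. Then $\varphi(\exp(-v)-1)=1$. Since $y.\exp(-v)=0$, we get $\varphi(dy)=-y$, while $\varphi(dx)=0$. So $\varphi\circ d$ is not inner.\qed

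\section{Nilpotent Cocycles}

A homogeneous cocycle $d$ is {\it nilpotent} if it has negative weight for some nonnegative homogeneous weight function. We then also call $(L,d)$ nilpotent. By Lemma \ref{least}, there is an integer-valued weight function $\ell$, the {\it level}, with
$$\ell(x)=\max(0,\ell(dx)+1).$$
A nilpotent cocycle cannot satisfy $dx=xv$ with $x,v\neq0$.

The pair $(L,d)$ is {\it tight} if $L=K\oplus L_+$ has a second grading by nonnegative integers, again called the level, where $K$ has level $0$, $L_+$ has positive level, $d$ has level $-1$, and $d$ is injective on $L_+$. If $d$ is nilpotent, then passing to the associated graded algebra for $\ell$ gives a tight pair.

\begin{lemma}\label{tight}
Let $(L,d)$ be admissible and tight. Then $L_+$ is free. For every $a\in L_+\setminus[L_+,L_+]$, some bihomogeneous derived cocycle $d'$ has $d'(K)=0$ and $d'a\notin L_+U$. The space $L_+/[L_+,L_+]$ is nonzero in at most $n$ levels.
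\end{lemma}

\proof By Lemma \ref{free}, $H_q(L_+,\F)=0$ for $q\geq1$. In a given level, $\F$ may be replaced by $\F_m$ for large $m$. Since $\F_m^+$ is projective, $H_2(L_+,\kk)=0$. The second assertion follows from Lemma \ref{detect}(iii). If $a$ has level $j$, the resulting $d'$ has level $-j$, so it vanishes below level $j$. Thus $n+1$ distinct levels would give a triangular matrix with nonzero diagonal, contrary to (A2) for large $D$.\qed

Put $C=(e_0+2)^2$.

\begin{lemma}\label{exact}
Let $(L,d)$ be admissible and tight, and let $c\in U$ be bihomogeneous of level $j$. Let $h\geq0$, and suppose that
\begin{itemize}
\item[{\rm (i)}] $j\geq C(h+1)$, and $L_+/[L_+,L_+]$ vanishes in the levels $h+1,\ldots,j$;
\item[{\rm (ii)}] $\varphi_b(c)=0$ whenever $\deg b>0$.
\end{itemize}
Then $c\in d([L_+,L_+])$.
\end{lemma}

\proof By (i), an element of $U$ of degree $s$ and level at most $j$ has level at most $hs$. Let $J=U_{\geq e+1}$, which contains $d(L)$. Write $c=\sum a_iu_i$, where the $a_i$ are free generators of $L_+$. Each $u_i$ has level at least $j-h>h(e+1)$, so $c\in L_+J$.

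We claim that $c\in L_+.\F^+(J)+S^{>m}(J)$ for all $m$. We have just seen this for $m=1$. Let $m\geq2$, and suppose that $c$ is congruent modulo this space to a bihomogeneous $c'\in S^m(J)$. Regard $c'$ as a symmetric tensor and write
$$c'=\sum_pc_p.(1\ot p),\qquad c_p\in U,$$
where $p$ runs over a bihomogeneous basis of $J^{\ot(m-1)}$, with its unshifted gradings. We show that every $c_p$ lies in $L_+U$.

If $\deg p>me$, the corresponding coordinate on $S^m(U)$ extends to a map $\varphi:\F_m^+\to U$ of negative degree. Then $\varphi(c)=0$ by (ii) and Lemma \ref{detect}(ii), and $\varphi(c)\equiv c_p$ modulo $L_+U$. If $\deg p\leq me$, then $(m-1)(e+1)\leq me$, so $m\leq e+1$. A nonzero $c_p$ then has level at least $j-e-he(e+1)>0$.

Thus $c'$ vanishes in $H_0(L_+,U^{\ot m})$. The quotient $U^{\ot m}/J^{\ot m}$ is filtered by modules $J^{\ot i}\ot(U/J)\ot U^{\ot(m-i-1)}$. These are projective over $U(L_+)$, because $L_+$ is free and $m\geq2$. Hence $c'$ vanishes in $H_0(L_+,J^{\ot m})$, and so in $H_0(L_+,S^m(J))$. This proves the claim.

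Comparing levels for large $m$ gives $c\in L_+.\F^+(J)$. Let $I_+$ be the augmentation ideal of $U(L_+)$. Under Lemma \ref{free}, $L_+.\F^+(J)$ corresponds to $I_+^2\oplus(I_+\ot S^{>0}(P'))$. Its elements of filtration degree at most one are the $y.1=dy$ with $y\in L_+\cap I_+^2=[L_+,L_+]$.\qed

\begin{corollary}\label{bound}
Let $r=(2C)^n$. In an admissible tight pair, $L_+$ is generated in levels at most $r$. In an admissible nilpotent pair, $\ell(x)\leq r\deg x$ for homogeneous $x$.
\end{corollary}

\proof Let $a$ be a free generator of level $h'$, and let $h$ be the preceding level containing generators, or $0$ if there is none. By (A1), $c=da$ satisfies (ii) above. Since $d$ is injective on $L_+$, the lemma forces $h'\leq C(h+1)$. There are at most $n$ such levels. The second statement follows by passing to the associated tight pair.\qed

Set $R=C(r+1)+1$ and $\eta=1/R!$. These depend only on $n$ and $e_0$.

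\begin{proposition}\label{descent}
Let $w_0\geq0$ be integer-valued, let $\kappa\in\eta\Z$, and let $w$ be given by Lemma \ref{least}. Assume one of the following:
\begin{itemize}
\item[{\rm (a)}] $(L,d)$ is admissible and $w_0$ is homogeneous;
\item[{\rm (b)}] $w_0$ is proper, all cocycles of negative weight for $w$ vanish, and $(\gr L,\db)$, graded by weight, is admissible.
\end{itemize}
If $\db$ is nilpotent, then $d$ has weight at most $\kappa-\eta$ for some $\eta\Z$-valued weight function $w'\geq w$ of the same kind.
\end{proposition}

\proof Let $L^0$ be the tight algebra associated with $(\gr L,\db)$. Choose a basis $\{x_i\}$ of $L$, homogeneous in case (a), which is adapted to $w$ and whose image in $\gr L$ is adapted to $\ell$. Let $w_i$ and $\ell_i$ be the weight and level of $x_i$. By Lemma \ref{least}, $w_i\in\Z$ when $\ell_i=0$. Otherwise $dx_i$ contains a monomial of weight $w_i+\kappa$ and level $\ell_i-1$. By induction,
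\begin{equation}\label{integral}
w_i+\kappa\ell_i\in\Z\quad\mbox{for all }i.
\end{equation}

Call the PBW expansions of $[x_i,x_k]$ and of $dx_i$ {\it rules}. The first has nominal weight $w_i+w_k$, nominal level $\ell_i+\ell_k$, and {\it size} $\ell_i+\ell_k$. The second has nominal weight $w_i+\kappa$, nominal level $\ell_i-1$, and size $\ell_i$. A term has {\it order} $t$ if its weight is $t\eta$ below the nominal weight. Its {\it excess} is its level minus the nominal level. It is {\it good} if its excess is at most its order. Terms of order $0$ are good. If all terms are good, then $w'(x_i)=w_i+\eta\ell_i$ has the required properties.

We change the basis by induction on $t\geq1$, and for fixed $t$ by induction on $j\geq0$. Assume that all terms of order less than $t$ are good, as are the terms of order $t$ in rules of size less than $j$. Order and excess are additive under substitution, so we have:
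\begin{itemize}
\item[$(*)$] If rules are applied repeatedly to a good term which has positive order or has level less than $j$, then all resulting terms of order at most $t$ are good.
\end{itemize}

First let $\ell_i=j$, and suppose that $dx_i$ has bad terms of order $t$. Let $m>t$ be their largest excess, and let $c\in U(L^0)$ be the sum of those of excess $m$. By (\ref{integral}), $m(\kappa-t\eta/m)\in\Z$. The number $\kappa-t\eta/m$ lies strictly between $\kappa-\eta$ and $\kappa$, so it is not in $\eta\Z$. Hence $m>R$, and $c$ has level at least $C(r+1)$.

For $\deg b>0$ we have $\varphi_b(dx_i)=d_b(x_i)=0$, by (A1) or by hypothesis (b). Compute these coordinates using (\ref{rewrite}) and the rules. By $(*)$, the good terms of $dx_i$ contribute nothing of order $t$ and excess $m$. So the part of order $t$ and excess $m$ is exactly $\varphi_b(c)$, computed in $L^0$, and it must vanish. By Lemma \ref{exact}, $c$ is the value of the cocycle of $L^0$ on some element. Lift that element to $y\in L$ of weight $w_i-t\eta$, and replace $x_i$ by $x_i-y$. This lowers $m$, and after finitely many repetitions no bad term of order $t$ remains.

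These replacements do not affect any term of order less than $t$. Nor do they disturb the terms of order $t$ in rules already treated, since the terms of order $0$ in those rules have level less than $j$.

Next let $\ell_i+\ell_k=j$. By $(*)$, all terms of order at most $t$ in $x_i\,dx_k-x_k\,dx_i$ are good. Suppose that $[x_i,x_k]$ had bad terms of order $t$. Those of largest excess form a nonzero element of $L^0_+$. By tightness, applying $d$ would then give a bad term of order $t$ in $d[x_i,x_k]$, a contradiction. This completes the induction. Weights are nonnegative, so each $x_i$ is changed only finitely often.\qed

\begin{corollary}\label{degenerate}
Let $(L,d)$ be admissible and not nilpotent. Let $w_0$ be generated by nonnegative integer weights on finitely many homogeneous generators. Then for some $\kappa\geq0$, the function $w$ of Lemma \ref{least} exists and $(\gr L,\db)$ is not nilpotent.
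\end{corollary}

\proof The function $w$ exists for large $\kappa$, and does not exist for $\kappa<0$. Take the least $\kappa\in\eta\Z$ for which it exists.\qed

\section{Graded Lie Algebras}

Throughout this section, $(L,d)$ is admissible. Its {\it truncation} $L^{[D]}$ is the quotient of $L$ by the largest graded invariant ideal contained in $L_{>D}$. It agrees with $L$ in degrees at most $D$.

\begin{lemma}\label{truncated}
Suppose that $L=L^{[D]}$.
\begin{itemize}
\item[{\rm (i)}] $L$ is finitely generated, and every finitely generated graded subalgebra has finite-dimensional total homology.
\item[{\rm (ii)}] All elliptic elements have degree at most $D$, and they satisfy $dx=xv$ with the same $v$.
\item[{\rm (iii)}] A graded subalgebra without elliptic elements is free.
\end{itemize}
\end{lemma}

\proof (i) Run the construction of Lemma \ref{least} with $\kappa=1$, taking $w_0=-\infty$ on $L_{>D}$ and $w_0=0$ elsewhere. The sequence is bounded above by $0$. The set where its limit $w$ equals $-\infty$ is an invariant ideal in $L_{>D}$, hence is zero. With level $-w$, the pair $(\gr L,\db)$ is tight, with $K=L/L_{>D}$ and $L_+=\gr L_{>D}$.

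By Lemma \ref{tight}, $H_2(L_+,\kk)=0$. Hence $H_2(L_{>D},\kk)=0$, and $L_{>D}$ is free. By the same lemma, derived cocycles give a separating family of $K$-module maps $L_+/[L_+,L_+]\to U(K)$. By (A2), at most $n$ of them suffice. As $U(K)$ is noetherian, $L_+/[L_+,L_+]$ is finitely generated. So $\gr L$ and $L$ are finitely generated.

If $B$ is a finitely generated graded subalgebra, then $B_{>D}$ is free. Its abelianization is finitely generated over the noetherian ring $U(B/B_{>D})$. The Hochschild--Serre spectral sequence now gives (i).

(ii) An elliptic element generates an invariant ideal, so it has degree at most $D$. Two different values of $v$ would contradict (A1), by Proposition \ref{separate} applied to $d-\delta_v$.

(iii) Since $H_2$ commutes with direct limits, we may assume that the subalgebra $B$ is finitely generated. By (i), it has finite cohomological dimension $q$. Suppose that $q\geq2$. Every class in $H_q(B,\kk)$ then lifts to all the $\F_m$. Apply Proposition \ref{lift} to the top degree of $H_q(B,\kk)$. The space $A$ is nonzero and finite-dimensional, so the components of $\rho$ have a common eigenvector. This gives an elliptic element of $B$.\qed

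\begin{lemma}\label{semidirect}
Suppose that $L=K\oplus L_+$ is finitely generated and has a second discrete nonnegative grading $\nu$, for which $d$ is homogeneous, $K=L_{\nu=0}$, and $L_+=L_{\nu>0}$. Assume that $K$ is finite-dimensional, $d(K)=0$, and $L_+$ is free and has no elliptic elements. Then $d$ is nilpotent, and $K\neq0$ unless $L=0$.
\end{lemma}

\proof We may assume that $L_+\neq0$. The $K$-module $H_1(L_+,\kk)$ is finitely generated. Let $h$ be its top $\nu$-degree, and apply Proposition \ref{lift} with $B=L_+$ and $q=1$. We first show that $A=0$.

The $K$-module $A$ is finitely generated, and $\rho$ is $K$-linear and raises the original degree by $e$. Write the free $K$-module $U_{\nu=\kappa}$ as $U(K)\ot Y$. Then $A\ot U_{\nu=\kappa}$ is free on $A\ot Y$, and $\rho(A)\subseteq U(K).(A_1\ot Y_1)$ for finite-dimensional graded subspaces $A_1$ and $Y_1$. Let
$$A'=\{a\in A\mid\rho(a)\in A\ot U_{\leq e}\}.$$
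This space contains the lowest component of $A$. It is stable under the components of $\rho$, since they commute. Looking at the top degree in the second factor gives $\rho(A')\subseteq U(K)_{\leq e}.(A_1\ot Y_1)$, which is finite-dimensional. So if $A\neq0$, it contains a nonzero finite-dimensional graded subspace stable under the components. This contains a homogeneous common eigenvector, which gives an elliptic element of $L_+$. Thus $A=0$.

Let $\mathcal D$ be the set of bihomogeneous derived cocycles of $\nu$-degree $-h$. They map $L_{\nu\leq h}$ into $U(K)$, and vanish on the subalgebra $L'$ generated by $L_{\nu<h}$. By Lemma \ref{detect}(iii), they separate the classes of $\nu$-degree $h$ in $H_1(L_+,\kk)$. If $K=0$, a nonzero member of $\mathcal D$ takes a nonzero scalar value and has negative degree, which is impossible. So $K\neq0$.

The common kernel of $\mathcal D$ is $L'$. Indeed, for $y\in L_+$ we have $d'y=\sum_a(\partial_ay)\,d'a$. Here $a$ runs over the free generators of $\nu$-degree $h$, and $\partial_ay\in U(L_+)$ is the Fox derivative. Since $U=U(L_+)\ot U(K)$, the vanishing of all $d'y$ forces all $\partial_ay=0$. Then $y$ is killed by the derivation $y\mapsto\sum_a\mathrm{ad}(\partial_ay)a$, which counts the letters $a$.

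Let $d'\in\mathcal D$ have degree $e'$, and let $y\in L_{\nu\leq h}$. As $d'y\in U(K)$,
$$\Phi_{d,d'}(y)=T_{d'}(dy)\in U\ot U_{\geq e'+1}.$$
The coordinates $\Phi_p$ with $\deg p\geq e'+1$ have degree at most $e-1$. They are inner and vanish on $K$, so they are zero. Thus $T_{d'}(dy)=0$, and Lemma \ref{kerT} gives $dy\in U(L')$. In particular $L'$ is invariant, and $d$ is nilpotent on it by induction on $h$. Giving large weights to the remaining generators shows that $d$ is nilpotent on $L$.\qed

\begin{lemma}\label{deep}
If $d$ vanishes on $L_{\leq s}\neq0$, where $s\geq e+1$, then $d$ is nilpotent.
\end{lemma}

\proof Let $B_0=K=\ker d$, let $B_{j+1}$ be generated by $\{x\mid dx\in U(B_j)\}$, and let $B=\bigcup_jB_j$. Then $d$ is nilpotent on $B$, and $dx\in U(B)$ implies $x\in B$. Suppose that $B\neq L$. Let $A$ be the image in $L/B$ of the space of those $y$ with
$$dy\equiv\sum_ia_iu_i\pmod{U(B)},\qquad a_i\in L,$$
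where $\{u_i\}$ is a basis of $U_{\leq e}\subseteq U(K)$. Put $\rho(y)=\sum a_i\ot u_i\in(L/B)\ot U_{\leq e}$. The lowest component of $L/B$ has degree greater than $e$, so it lies in $A$.

By (A1), and since $K\neq0$, the coordinates $\Phi_p$ of $\Phi_{d,d}$ vanish unless $\deg p<\min(e+1,2e)$. In particular, only $p\in U(K)$ occur. Modulo $U(B)\ot U(B)$, we therefore have
$$\sum_i(u_i\ot da_i+da_i\ot u_i)\equiv\sum_p\Delta(\Phi_p(y))(1\ot p).$$
Filter $U$ by the spaces $(\kk+L)^jU(B)$. The left side lies in $U(B)\ot U+U\ot U(B)$, while the coproduct of a symbol of degree at least two has mixed terms. So the $\Phi_p(y)$, and hence the $da_i$, have filtration degree at most one.

Write $\sum u_i\ot da_i\equiv\sum_a(1\ot a)c_a$, where $a$ runs over a basis of $L/B$ and $c_a\in U_{\leq e}\ot U(B)$. The right side above has the form $\sum_a\Delta(a)c'_a$. Hence $c_a=c_a^{\op}$, and $\Phi_{d,d}(y)\equiv\sum_a\Delta(a)c_a$. It follows that $\rho(A)\subseteq A\ot U_{\leq e}$, and that the components $\rho_\lambda$ generate a commutative graded algebra $\Gamma$. Choose a nonzero homogeneous $y\in A$ whose annihilator in $\Gamma$ is prime.

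Suppose first that only components of degree $0$ act nontrivially on $\Gamma y$. Then $\Gamma y=\kk y$, and $\rho(y)=y\ot v$ with $v\in U_e$. Thus $\Phi_{d,d}(y)\equiv\Delta(y)(v\ot v)$. The part with $\deg p=2e$ is $\Delta(y)(1\ot\sigma(v)v)$, so $v=0$. This puts $y$ in $B$, a contradiction.

Otherwise, take $\lambda\in U_j^*$ with $j$ least such that $\tau=\rho_\lambda$ is nonzero on $\Gamma y$. Then $\tau$ has positive degree and is injective on $\Gamma y$. Put $d_0=d$, and let $d_{k+1}=\sum_p\lambda(p)\Phi_p$, formed from $\Phi_{d_k,d}$. These derived cocycles kill $K$ and map $B$ into $U(B)$. We claim that
$$d_k(z)\equiv d(\tau^kz)\pmod{U(B)}\qquad\mbox{for }z\in\Gamma y.$$
If this holds for $k$, then $\Phi_{d_k,d}(z)\equiv\sum\Delta(a)c_a$, where the $c_a$ belong to $\tau^kz$. Now $u\ot u'=\sum\Delta(u_{(1)})(1\ot\sigma(u_{(2)})u')$. By the minimality of $j$, applying $\lambda$ leaves only $u\,\lambda(u')$. This proves the claim for $k+1$.

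Fix a large $t$, and consider the matrix with entries $d_{tk}(\tau^{ti}y)$ for $0\leq i,k\leq n$. Give weight $1$ to $B\setminus0$ and a large constant weight to $L\setminus B$, so that $\gr U$ is a polynomial ring. The entries all have the same weight, since each $\rho_\mu$ is zero or injective on $\Gamma y$. Their leading terms form a Hankel matrix $(h_{i+k})$. Each $h_m$ is linear in the variables from $L/B$, and different $h_m$ involve variables of different degrees. So the $h_m$ are algebraically independent, and the determinant is nonzero. This contradicts (A2) for large $D$.\qed

\begin{proposition}\label{witness}
Let $s\geq e+1$, with $L_{\leq s}\neq0$, and let $D=(1+re)s+e$. If $d$ is nilpotent on $L^{[D]}$, then it is nilpotent on $L$.
\end{proposition}

\proof Take a homogeneous basis of $L^{[D]}$ adapted to $\ell$. Let $Y$ consist of its elements $y$ with $\deg y+e\,\ell(y)\leq(1+re)s$. By Corollary \ref{bound}, the span of $Y$ contains $L_{\leq s}$. For $y\in Y$, the element $dy$ is a polynomial in $Y$ of level less than $\ell(y)$. It has degree at most $D$, so the same formula holds in $L$. Thus $Y$ generates an invariant subalgebra $B\supseteq L_{\leq s}$. The levels generate a weight function $\beta$ on $B$ for which $d$ has weight at most $-1$.

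This argument applies to every larger $s$. So $d$ is nilpotent on $L$ as soon as it is nilpotent on all $L^{[D']}$ with $D'\geq D$. By Lemma \ref{truncated}, we may therefore assume that $L$ is finitely generated.

Extend $Y$ to a finite generating set. Give the new generators weights so large that the resulting function $w_0$ agrees with $\beta$ on $L_{\leq s}$. If $d$ is not nilpotent, take $\kappa\geq0$ and $w$ from Corollary \ref{degenerate}. On $B$ we have $w_0\leq w\leq\beta$. Hence $w(dx)\leq w(x)-1$ for $x\in L_{\leq s}$, and $\db$ vanishes in degrees at most $s$. By Lemma \ref{deep}, $\db$ is nilpotent, a contradiction.\qed

\begin{theorem}\label{graded}
If $(L,d)$ is admissible, then $d-\delta_v$ is nilpotent for some $v\in U_e$.
\end{theorem}

\proof We may assume that $L\neq0$. Choose $s$ and $D$ as in Proposition \ref{witness}, so that we may also assume $L=L^{[D]}$. If $L$ had no elliptic elements, it would be free by Lemma \ref{truncated}. This contradicts Lemma \ref{semidirect} with $\nu=\deg$. So after subtracting an inner cocycle, we have $K=\ker d\neq0$.

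Suppose that $d$ is not nilpotent. Among such truncated admissible pairs with the same $e$ and the same dimensions in degrees at most $D$, choose one with $\dim K$ maximal. This is possible because $K\subseteq L_{\leq D}$. Give weight $0$ to $K$ and weight $1$ to finitely many further generators, and apply Corollary \ref{degenerate}. The elements of weight $0$ for $w$ are exactly those of $K$.

By Proposition \ref{witness}, $\db$ is not nilpotent on $L_1=(\gr L)^{[D]}$. The weight induces a second grading $\nu$ of $L_1$, with $K$ in degree $0$. By maximality, $K$ is the kernel of $\db$ on $L_1$. By Lemma \ref{truncated}, $(L_1)_{\nu>0}$ has no elliptic elements and is free. Lemma \ref{semidirect} now shows that $\db$ is nilpotent on $L_1$, a contradiction.\qed

\section{Splittings}

We return to Lie algebras without a grading.

\begin{proposition}\label{zero}
If $L$ is finitely generated and $H^1(L,U)\neq0$, then some noninner cocycle has weight at most $0$ for some proper weight function.
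\end{proposition}

\proof Let $X$ be a set of $n$ nonzero generators, and let $w_0$ be the word length. Choose $e_0$ so that some noninner cocycle has weight at most $e_0$, and let $\eta$ be as in \S4. Let $\kappa\in\eta\Z_{\geq0}$ be least such that a noninner cocycle $d$ has weight at most $\kappa$ for an $\eta\Z$-valued $w\geq w_0$. Suppose that $\kappa>0$, and choose $(d,w)$ with $\sum_{x\in X}w(x)$ minimal.

For any pair realizing $\kappa$, the pair $(\gr L,\db)$ is admissible, with $e=\kappa$. Indeed, the $d_b$ of weight less than $\kappa$ are inner, which gives (A1). Condition (A2) is Lemma \ref{rank} of the Appendix. By Theorem \ref{graded}, we may subtract an inner cocycle from $d$ and assume that $\db$ is nilpotent.

Let $w'\leq w$ be the function of Lemma \ref{least} for $d$, $w_0$, and $\kappa$, and let $\db'$ be the corresponding leading term. Then $w'=w$ on $X$. So the natural homomorphism $\pi:\mathrm{gr}_wL\to\mathrm{gr}_{w'}L$ is nonzero, and it intertwines $\db$ and $\db'$. Take a homogeneous $x$ of least level with $\pi x\neq0$. Then $\db x$ is a polynomial without constant term in elements of lower level, so $\db'(\pi x)=0$. By Theorem \ref{graded}, some $\db'-\delta_v$ is nilpotent, and evaluating it at $\pi x$ shows that $v=0$. Proposition \ref{descent}(b) now lowers $\kappa$ by $\eta$, a contradiction.\qed

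\begin{lemma}\label{square}
Under the same hypotheses, there is a nonzero cocycle $d$ such that either $\Phi_{d,d}=0$, or $\Phi_{d,d}=\Delta\circ d$ and $d\neq\delta$.
\end{lemma}

\proof Use the weight function of Proposition \ref{zero}. If $d'$ and $d''$ have weights at most $\kappa'$ and $\kappa''$, then the coordinate $\Phi_p$ in (\ref{Phi}) has weight at most $\kappa'+\kappa''-w(p)$. The weights of nonzero cocycles are bounded below, as $L$ is finitely generated. If the least of them is negative, a cocycle of that weight has $\Phi_{d,d}=0$.

Otherwise, let $\Gamma$ be the finite-dimensional space of cocycles of weight at most $0$. Only $p=1$ can occur, so $\Phi_{d',d''}=\Delta\circ(d'*d'')$ defines a commutative product on $\Gamma$. Its identity is $\delta$, and $\Gamma\neq\kk\delta$. A homogeneous quadratic self-map of a nonzero finite-dimensional space over $\kk$ maps some line into itself. Applying this to a complement of $\kk\delta$ gives $d\notin\kk\delta$ with $d*d\in\kk d+\kk\delta$. The algebra $\kk d+\kk\delta$ is $\kk\times\kk$ or $\kk[t]/(t^2)$, and the lemma follows.\qed

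\begin{theorem}\label{main}
Let $L$ be a finitely generated Lie algebra over an algebraically closed field of characteristic $0$. Then $H^1(L,U(L))\neq0$ if and only if one of the following holds:
\begin{itemize}
\item[{\rm (i)}] $L=A*B$ for nonzero subalgebras $A$ and $B$;
\item[{\rm (ii)}] $L=K\langle E\rangle$ for a subalgebra $K$ and a $K$-submodule $E\supseteq K$, where $E/K$ is isomorphic to a nonzero left ideal of $U(K)$.
\end{itemize}
\end{theorem}

\proof In case (i), there is a cocycle equal to $0$ on $A$ and to $\delta$ on $B$. In case (ii), the map $E\to E/K\subseteq U(K)$ extends to a cocycle. A nonzero inner cocycle is injective and takes values in $I$, so neither of these is inner.

Conversely, take $d$ from Lemma \ref{square}, with $\Phi_{d,d}=\theta\,\Delta\circ d$ and $\theta\in\{0,1\}$. Write $T=T_d$ and $K=\ker d\subseteq L$. Applying (\ref{retract}) to $u.(\xi\ot\xi)$ for $u\in I$ gives
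\begin{equation}\label{RB}
(d\ot d)\Delta(u)=T(du)+T(du)^{\op}-\theta\,\Delta(du).
\end{equation}
Hence $N=\ker(d|_I)$ is a coideal. The coalgebra map $U/UK\to U/N$ is injective on the space $L/K$ of primitive elements, so it is injective. Thus $N=UK$ (cf.\ \cite{N}). We also use the map $\partial:U\to U\ot U$ defined by
$$\partial x=(1\ot\sigma)\Delta(dx),\qquad\partial(uv)=\partial(u)(1\ot v)+(u\ot1)\partial(v).$$
It is well defined because $d$ is a cocycle.

\medskip
{\it Case $\theta=0$.} Let $E=\{x\in L\mid dx\in U(K)\}$ and $J=d(I)$. By (\ref{RB}), $T(J)\subseteq J\ot U$. So $J$ is generated by $J_0=J\cap U(K)$, by Lemma \ref{kerT}. If $u\in I$ and $du\in J_0$, then (\ref{RB}) shows that $u$ is primitive in $U/UK$. Hence $d$ identifies $E/K$ with the nonzero left ideal $J_0$. Moreover $I=UE$, so $E$ generates $L$, by the PBW theorem.

Let $M$ be a vector space complement of $K$ in $E$. The enveloping algebra of $K\langle E\rangle$ is spanned by the products $y_1\cdots y_mu$ with $y_i\in M$ and $u\in U(K)$. In $U$, apply $\partial$ a total of $m$ times, always to the last factor. This kills the shorter products. With $v^i=dy_i$, it sends $y_1\cdots y_mu$ to
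$$\sum v^1_{(1)}\ot\sigma(v^1_{(2)})v^2_{(1)}\ot\cdots\ot\sigma(v^m_{(2)})u.$$
This is the image of $v^1\ot\cdots\ot v^m\ot u$ under a linear automorphism of $U(K)^{\ot(m+1)}$. So $\bigoplus_mM^{\ot m}\ot U(K)$ embeds in $U$, and $L=K\langle E\rangle$.

\medskip
{\it Case $\theta=1$.} Let $P$ be the transpose of $d$, acting on the commutative algebra $U^*$. Then (\ref{RB}) is the Rota--Baxter identity \cite{R}
$$P\lambda\cdot P\mu=P(\lambda\,P\mu+\mu\,P\lambda-\lambda\mu).$$
Put $f=P(1)=\ep\circ d$. Induction on the degree gives $g(f)=P(g(f)-g(f-1))$ for every polynomial $g$ with $g(0)=0$. Fix $x\in L$, and take $m\geq2$ larger than the PBW degree of $dx$. Choose $g$ congruent to $t$ modulo $t^m$ and to $t+1$ modulo $(t+1)^m$. Then $g(f)-g(f-1)$ is a multiple of $f^m$, so it kills $dx$. Evaluating at $x$ gives $f(x)=0$. Thus $f=0$, and taking $\mu=1$ above gives $P^2=P$.

The cocycle $\delta-d$ also satisfies (\ref{RB}). With $A=K$ and $B=\ker(\delta-d)$, we obtain $I=UA\oplus UB$. So $A$ and $B$ are nonzero and generate $L$. The map $\partial$ is zero on $U(A)$, and is $u\mapsto u\ot1-1\ot u$ on $U(B)$. Let $\partial'$ be $\partial$ followed by the projection onto $I\ot I$. Consider a product $u_1\cdots u_m$ of elements taken alternately from the augmentation ideals of $U(A)$ and $U(B)$. Applying $\partial'$ to the last factor $m-1$ times sends it to $\pm u_1\ot\cdots\ot u_m$, and kills the shorter products. Hence $U(A*B)\to U$ is injective, and $L=A*B$.\qed

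\section{Examples}

The first example shows that case (ii) cannot be dropped. The second shows how the theorem can be applied inductively.

\begin{example}
(A free adjunction that is not a free product)
\end{example}

Let $K$ be abelian with basis $x,y$, and let $E$ be the direct sum of $K$ and the augmentation ideal of $U(K)$. Then
$$L=K\langle E\rangle=\langle x,y,a,b\mid[x,y]=0,\ [y,a]=[x,b]\rangle.$$
The image of $H_2(L,\kk)$ in $\bigwedge^2H_1(L,\kk)$ is spanned by $x\wedge y$ and $y\wedge a-x\wedge b$. This plane contains a nondegenerate element and just one line of decomposable elements. So it is not compatible with any nontrivial direct decomposition of $H_1(L,\kk)$. If $L=A*B$, one factor must therefore be perfect. That factor is zero, since $L$ is graded.

\begin{example}
(Cohomological dimension one)
\end{example}

Let $L\neq0$ be finitely generated of cohomological dimension one. Then $I$ is finitely generated and projective. If $H^1(L,U)$ were zero, the dual of $I\to U$ would be an isomorphism, and so would $I\to U$. Thus Theorem \ref{main} applies.

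Fix a skew field $Q\supseteq U$ \cite{C1}. We show that $L$ is free by induction on $\dim_QQ\ot_UI$. In case (i), this dimension is the sum of the positive dimensions for $A$ and $B$. In case (ii), $U(K)$ is hereditary, so the ideal $M=E/K$ is projective and $E=K\oplus M$. Hence $K$ is a retract of $L$, and $I\cong U\ot_{U(K)}(U(K)K\oplus M)$. By induction $K$ is free. Then $M$ is a free module \cite{C2}, so $L$ is free.

\section{Appendix: A Rank Lemma}

We use the following theorem of Cohn \cite{C1}. If a ring has a separated $\Z$-filtration whose associated graded ring is a commutative domain, then it embeds in a skew field to which the degree function extends as a valuation.

\begin{lemma}\label{rank}
Let $L$ be generated by $n$ elements, and let $w$ be a proper weight function. Let $x_0,\ldots,x_n\in L$, and let $d_j$ be a cocycle of weight at most $\kappa_j$ for $0\leq j\leq n$. Then for every $D$, the matrix $(\db_j(\bar x_i))$ is singular over the skew field of fractions of $\overline U=U(\gr L/(\gr L)_{>D})$.
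\end{lemma}

\proof Suppose not. The ring $\overline U$ is a graded Ore domain, and homogeneous column operations lift to the cocycles. After permuting rows, we may therefore assume that the matrix over $\overline U$ is triangular with nonzero diagonal.

Put $\chi(x)=w(x)$ if $w(x)\leq D$, and $\chi(x)=0$ otherwise. For small rational $t>0$, let
$$\omega=w+t\chi+t^2.$$
Since $w$ is discrete and $\chi$ is bounded, $\omega$ is a weight function, and it satisfies $\omega([x,y])\leq\omega(x)+\omega(y)-t^2$. So $\mathrm{gr}_\omega U$ is a polynomial ring, and $\omega$ extends to a skew field $Q\supseteq U$.

Let $s_{ij}=\omega(d_j(x_i))-(1+t)(w(x_i)+\kappa_j)$. As $t\to0$, we have $s_{ij}=O(t^2)$ if the corresponding entry is nonzero in $\overline U$. Otherwise $s_{ij}\leq-ct$, for a constant $c>0$. By triangularity, after adding suitable constants to the weights of rows and columns, the diagonal entries have weight $0$ and all other entries have negative weight. Such a matrix kills no nonzero column over $Q$, as one sees from a coordinate of largest weight. So $(d_j(x_i))$ is invertible over $Q$.

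On the other hand, if $y_1,\ldots,y_n$ generate $L$, then $x_i=\sum_ku_{ik}y_k$ for some $u_{ik}\in U$. Hence $d_j(x_i)=\sum_ku_{ik}d_j(y_k)$, and the matrix has rank at most $n$.\qed

\end{document}
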